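# Wilks-type theorems and incidental parameter bias in quantile regression with many fixed effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ordinary, unsmoothed quantile regression estimator of finitely many slopes in the presence of $p$ nuisance coefficients, when $p^2$ is comparable to or larger than the sample size $n$. The nuisance design is arbitrary, and the density-weighted mean of the regressors of interest is assumed to lie in its span. If the maximal leverage $h$ satisfies $h^2p\log n\to0$, the estimator is asymptotically normal around an explicit bias of order $p/n$, and the quantile likelihood ratio statistic obeys a Wilks-type theorem. For balanced designs this permits $p$ up to $n^{2/3}$, apart from a logarithm, and covers two-way panels and networks with node effects. For i.i.d. errors independent of the regressors, $p=o(n)$ suffices. For a one-way panel with $N$ units and $T$ periods, we obtain the limit law and the validity of the half-panel jackknife when $N=o(T^3)$. The best previous condition we know for this estimator is $N(\log T)^2=o(T)$.

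## 1 Introduction

This paper is about the slope $\theta$ in the quantile regression model of Koenker and Bassett (1978),
$$Y_i=x_i^\top\theta+w_i^\top\beta+\varepsilon_i,\qquad P(\varepsilon_i\le0\mid x_i)=\tau,\qquad i=1,\dots,n, \tag{1}$$
where $\theta\in\mathbb R^k$ has fixed dimension and $\beta\in\mathbb R^p$ is a large nuisance parameter. Three designs motivate the problem. A one-way panel has an effect $\beta_i$ for each of $N$ units observed over $T$ periods. A two-way panel has effects $\beta_i+\beta'_j$ for unit $i$ and period $j$. A network has one response for each pair of nodes, with effects $\beta_i+\beta_j$ as in the $\beta$-model. In the last two designs $p^2\ge n$ always. In the first, $p^2\ge n$ as soon as $N\ge T$.

For smooth likelihoods, the estimator in these designs is known to have a normal limit with a bias that can be removed [Hahn and Newey (2004), Fernández-Val and Weidner (2016), Graham (2017)]. The proofs use higher order Taylor expansions, which the check loss does not admit. The theory of panel quantile regression has therefore required either $N\ll T$ or a smoothed estimator. To our knowledge, the limit law of the ordinary estimator has remained open even for one-way panels with $N/T$ tending to a positive constant.

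We obtain three results for independent observations.

- For a general nuisance design with $h^2p\log n\to0$, we find the limit laws of $\widehat\theta$ and of the likelihood ratio statistic, with an explicit bias. This requires a linearity condition on $x_i$, which we show cannot simply be omitted.
- For i.i.d. errors independent of the regressors, the bias vanishes and $p=o(n)$ suffices, with no leverage condition.
- For stationary one-way panels, the linearity condition holds automatically. The limit law and the half-panel jackknife are then valid for $N=o(T^3)$.

Our starting point is an idea of Yan, Li, Xu, Yang and Zhu (2012). In graph models with $p^2\asymp n$, they reduce the likelihood ratio statistic for all node parameters to a quadratic form in the scores, which concentrates around its trace. They control the remainder by entrywise bounds rather than by the dimension. We show that the effect of estimating $\beta$ on the score for $\theta$ is a *weighted* likelihood ratio statistic for $\beta$. We then carry out the same reduction for the check loss, and the resulting trace is the bias.

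### 1.1 Related work

Fixed effects quantile regression was introduced by Koenker (2004). Kato, Galvao and Montes-Rojas (2012) proved asymptotic normality when $N^2(\log N)^3/T\to0$. Galvao, Gu and Volgushev (2020) weakened this to $N(\log T)^2/T\to0$ for independent data. Galvao and Kato (2016) derived a bias for $N\asymp T$ after smoothing the objective. These papers also treat serial dependence, which we do not. Franguridi, Gafarov and Wüthrich (2020) compute a second order bias for the unsmoothed estimator with $p$ fixed.

For general designs, the normal approximations of Welsh (1989), He and Shao (2000) and Belloni et al. (2019) need conditions stronger than $p^2=o(n)$. The range $p\ll n^{2/3}$ was reached for smooth losses by Portnoy (1985) and Mammen (1989), following Huber (1973). Results with $p$ proportional to $n$ concern quantile regression with Gaussian designs [Bai et al. (2021)] or differentiable losses [Lei, Bickel and El Karoui (2018), Zhou, Venkataramanan and Zou (2026)]. Our division into a few random regressors and many controls follows the least squares theory of Cattaneo, Jansson and Newey (2018). Density-weighted partialling out is used by Belloni, Chernozhukov and Kato (2019).

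Several tools are borrowed. The dual variables are the regression rank scores of Gutenbrunner and Jurečková (1992). Their behaviour when one response is varied is also exploited by Gibbs, Cherian and Candès (2025). Conditioning on the responses is familiar from induced order statistics [Bhattacharya (1974)]. The perceptron-type covering in Lemma 3 follows Zhang (2002). Passing from concentration of a concave function to concentration of its derivative is a standard device in statistical mechanics.

Section 2 treats general designs and Section 3 treats one-way panels. Section 4 works out two examples, and Section 5 contains the proofs.

## 2 Limit theorems for a general design

Fix $\tau\in(0,1)$, and let $\psi(s)=\tau-1\{s\le0\}$ and $\rho(s)=s\psi(s)$. In (1), the pairs $(x_i,\varepsilon_i)$ are independent and their laws may depend on $n$. The matrix $W$ with rows $w_i^\top$ is deterministic and has rank $p\ge1$. Put
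$$h=\max_i w_i^\top(W^\top W)^{-1}w_i,\qquad Q(\theta')=\min_b\sum_i\rho(Y_i-x_i^\top\theta'-w_i^\top b).$$
Let $\widehat\theta$ be any measurable minimizer of $Q$. The fitted nuisance coefficients need not be unique.

Write $f_i(\cdot\mid x)$ and $F_i(\cdot\mid x)$ for the conditional density and distribution function of $\varepsilon_i$, and set $\phi_i=Ef_i(0\mid x_i)$. We use the following conditions, with a constant $K\ge1$ that does not depend on $n,i,x$.

**(A1)** For all $s$, $f_i(s\mid x)\le K$ and $K(1+|s|)f_i(s\mid x)\ge\min\{F_i(s\mid x),1-F_i(s\mid x)\}$. On $|s|\le1/K$, the first two derivatives of $f_i(\cdot\mid x)$ exist and are bounded by $K$.

**(A2)** For some deterministic matrix $\Pi$, the vectors $\tilde x_i=x_i-\Pi w_i$ satisfy $|\tilde x_i|\le K$ and $E[f_i(0\mid x_i)\tilde x_i]=0$ for each $i$.

**(A3)** The eigenvalues of $\Gamma=n^{-1}\sum_iE[f_i(0\mid x_i)\tilde x_i\tilde x_i^\top]$ are at least $1/K$.

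Condition (A1) allows normal, logistic, uniform and Cauchy errors, with scales depending on $i$ and $x_i$. Condition (A2) says that the density-weighted mean of $x_i$ is linear in $w_i$. Define
$$Z=n^{-1/2}\sum_i\tilde x_i\psi(\varepsilon_i),\qquad \Sigma=\operatorname{Var}(Z),\qquad H=\sum_i\phi_iw_iw_i^\top,$$
$$s_i^2=\tau(1-\tau)\,w_i^\top H^{-1}W^\top WH^{-1}w_i,\qquad B_n=-\frac1{2n}\Gamma^{-1}\sum_is_i^2\,E[f_i'(0\mid x_i)\tilde x_i]. \tag{2}$$
Under these conditions $|B_n|=O(p/n)$.

**Theorem 1.** *Assume (A1)–(A3) and*
$$h^2p\log n\to0. \tag{3}$$

*(a) We have $\sqrt n(\widehat\theta-\theta-B_n)=\Gamma^{-1}Z+o_p(1)$. Consequently,*
$$\sqrt n\,\Sigma^{-1/2}\Gamma(\widehat\theta-\theta-B_n)\xrightarrow{d}N(0,I_k).$$

*(b) We have $2\{Q(\theta+B_n)-Q(\widehat\theta)\}=Z^\top\Gamma^{-1}Z+o_p(1)$. Suppose also that $f_i(0\mid x)=\phi$ for all $i,x$, and that $nB_n^\top\Gamma\Sigma^{-1}\Gamma B_n\to\lambda_0<\infty$. Then*
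$$\frac{2\phi}{\tau(1-\tau)}\{Q(\theta)-Q(\widehat\theta)\}\xrightarrow{d}\chi_k^2(\lambda_0),$$
*the chi-square law with noncentrality $\lambda_0$.*

If $h\asymp p/n$, condition (3) reads $p^3\log n=o(n^2)$. Part (b) shows that the likelihood ratio test of Koenker and Bassett (1982) retains its classical limit exactly when $\lambda_0=0$.

The proof runs as follows. For $y\in\mathbb R^n$, linear programming duality gives
$$\min_b\sum_i\rho(y_i-w_i^\top b)=\max_{u\in\mathcal U}u^\top y,\qquad \mathcal U=\{u\in[\tau-1,\tau]^n:W^\top u=0\}.$$
If $y$ has a density, the maximizer $u(y)$ is almost surely unique. Put $e_i=\psi(y_i)-u_i(y)$. Then $y_ie_i\ge0$, and
$$\Lambda=\sum_iy_ie_i=\sum_i\rho(y_i)-\min_b\sum_i\rho(y_i-w_i^\top b)$$
is the likelihood ratio statistic for all $p$ nuisance coefficients.

Now take $y_i=\varepsilon_i-\tilde x_i^\top t$. The profile score at $\theta+t$ is $\sum_i\tilde x_i\psi(y_i)-\sum_i\tilde x_ie_i$. Since $e$ depends only on $y$, we may replace $\tilde x_i$ in the last sum by $E(\tilde x_i\mid y_i)$. By (A2), this conditional mean is approximately a multiple of $y_i$ near zero. What remains is a weighted version of $\Lambda$, which the following lemma evaluates.

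**Lemma 1.** *Assume (3). Let $y_1,\dots,y_n$ be independent, with densities $f_i$ and distribution functions $F_i$ satisfying:*

*(B1) $f_i\le K$, and $f_i$ is $K$-Lipschitz on $[-1/K,1/K]$;*

*(B2) $K(1+|s|)f_i(s)\ge\bar F_i(s)$, where $\bar F_i(s)=1-F_i(s)$ for $s>0$ and $\bar F_i(s)=F_i(s)$ for $s<0$;*

*(B3) $|F_i(0)-\tau|\le Kp/n$.*

*Define $H$ and $s_i^2$ as above, with $\phi_i=f_i(0)$. For deterministic weights $|\kappa_i|\le1$,*
$$\sum_i\kappa_iy_ie_i=\frac12\sum_i\kappa_i\phi_is_i^2+O_p\Big(p\sqrt{h\log n}+(p^3\log n)^{1/4}+\log n\Big). \tag{4}$$
*Moreover, with $\omega(s)=\int_0^{|s|}\min(r,1)\,dr$,*
$$\sum_i|e_i|=O_p(\sqrt{np}),\qquad \sum_i\omega(y_i)|e_i|=O_p\big(p\sqrt{h\log n}\big). \tag{5}$$

Since $h\ge p/n$, the error in (4) is $o_p(\sqrt n)$.

The bias has a simple form when the observations are homogeneous apart from the fixed effects.

**Corollary 1.** *Suppose that the column space of $W$ contains the constants and that $x_i=\Pi_0w_i+v_i$, where the pairs $(v_i,\varepsilon_i)$ have a common fixed law and $v_i$ is bounded. Assume (A1), (A3) and (3). Then Theorem 1 holds with*
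$$B_n=\frac pnB,\qquad B=-\frac{\tau(1-\tau)}{2\phi_1^2}\Gamma^{-1}E[f_1'(0\mid x_1)\tilde x_1].$$

*(a) For a complete network on $N\to\infty$ nodes, (3) holds and $\sqrt n(\widehat\theta-\theta)\xrightarrow{d}N(\sqrt2B,\Gamma^{-1}\Sigma\Gamma^{-1})$.*

*(b) For an $N\times T$ two-way panel, (3) holds if $\max(N,T)\log(NT)=o(\min(N,T)^2)$. Take $N,T$ even. Let $\bar\theta_1$ average the estimates from two halves of the units, and let $\bar\theta_2$ average those from two halves of the periods. Then*
$$\sqrt{NT}\,(3\widehat\theta-\bar\theta_1-\bar\theta_2-\theta)\xrightarrow{d}N(0,\Gamma^{-1}\Sigma\Gamma^{-1}).$$

The correction in (b) is the one proposed for smooth models by Fernández-Val and Weidner (2016). In the location-shift model, many more controls can be allowed.

**Theorem 2.** *Let the $\varepsilon_i$ be i.i.d. and independent of the $x_i$, with $\tau$-quantile zero and $E|\varepsilon_i|<\infty$. Suppose their density $f$ is fixed and absolutely continuous, with $f(0)>0$ and $\int|f'|<\infty$. Under (A2), (A3) and $p=o(n)$, the conclusions of Theorem 1 hold with $B_n=0$.*

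## 3 Limit theorems for the one-way panel

Consider $Y_{ij}=x_{ij}^\top\theta+\beta_i+\varepsilon_{ij}$ for $i\le N$ and $j\le T$, so that $n=NT$. The pairs $(x_{ij},\varepsilon_{ij})$ are independent, and are identically distributed within each unit. Their laws may differ between units. Let $f_i(\cdot\mid x)$ be the conditional error density in unit $i$, and put
$$\phi_i=Ef_i(0\mid x_{i1}),\qquad \tilde x_{ij}=x_{ij}-E[f_i(0\mid x_{i1})x_{i1}]/\phi_i.$$
For bounded regressors (A2) is automatic, and Theorem 1 covers $N\log(NT)=o(T^2)$. An exact formula for the mean score extends this range.

**Theorem 3.** *Assume $|x_{ij}|\le K$ and (A3). Suppose that on $|s|\le1/K$ the densities $f_i(s\mid x)$ lie in $[1/K,K]$ and have three continuous derivatives bounded by $K$. Let $T\to\infty$ and $N=o(T^3)$.*

*(a) The conclusions of Theorem 1 hold with $B_n=B/T$, where*
$$B=-\frac{\tau(1-\tau)}2\,\Gamma^{-1}\frac1N\sum_{i=1}^N\frac{E[f_i'(0\mid x_{i1})\tilde x_{i1}]}{\phi_i^2}.$$

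*(b) For even $T$, let $\bar\theta$ average the estimates from the two halves of the periods. Then*
$$\sqrt{NT}\,\Sigma^{-1/2}\Gamma(2\widehat\theta-\bar\theta-\theta)\xrightarrow{d}N(0,I_k).$$

Part (b) justifies the half-panel jackknife of Dhaene and Jochmans (2015) for the unsmoothed estimator. The range $N=o(T^3)$ is the one in which a remaining bias of order $T^{-2}$ is negligible, as for smooth panel models.

For general designs, we do not know whether (3) is optimal. For two-way panels and networks, (A2) is a real restriction: it excludes, for example, a deterministic nonadditive regressor. Section 4.2 shows that some such restriction is needed for general designs. Whether it is needed for these two particular designs remains open.

## 4 Two examples

### 4.1 The size of the bias

Let $x$ be a fair Bernoulli variable. Given $x$, let $\varepsilon=\sigma_x(G-z)$, where $G$ is standard normal, with density $\varphi$ and $\tau$-quantile $z$. Substitution in Theorem 3 gives
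$$B=-\frac{2\tau(1-\tau)z}{\varphi(z)^2}\cdot\frac{\sigma_0\sigma_1(\sigma_1-\sigma_0)}{(\sigma_0+\sigma_1)^2}.$$
For $\tau=0.75$, $\sigma_0=1$ and $\sigma_1=2$, we get $B\approx-0.557$ and $\Sigma^{1/2}/\Gamma\approx4.31$. At $N=1000$ and $T=20$, the limit law predicts a bias of $0.91$ standard errors, and coverage of $85\%$ for an uncorrected $95\%$ interval. These numbers come from the formulas, not from simulation.

### 4.2 A non-normal limit without (A2)

Take $\tau=1/2$, $x_i\equiv1$, true coefficients zero, and errors uniform on $[-1/2,1/2]$. For even $m$, form $m$ groups of $m$ observations, with group effects constrained to sum to zero. Add $m^2$ observations with $w_i=0$. Then (A1) and (3) hold, and $x$ is orthogonal to the controls, but (A2) fails.

Let $q_j$ be the average over groups of the $(m/2+j)$th order statistic. Each group's objective has slope $j$ between its order statistics of ranks $m/2+j$ and $m/2+j+1$. Hence the grouped part of $Q$ has slope $mj$ on $(q_j,q_{j+1})$. The moments of uniform order statistics and Lyapunov's theorem give $mq_j\xrightarrow{d}Z_1+j-1/2$, jointly for finitely many $j$, where $Z_1\sim N(0,1/4)$.

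The slope of the other part of $Q$ at $s/m$, divided by $m$, converges to $s-Z_2$, where $Z_2$ is an independent copy of $Z_1$. By convexity, $m\widehat\theta$ converges in law to the point where the strictly increasing function $s-Z_2+\operatorname{round}(s-Z_1)$ changes sign. This point has the form
$$\tfrac12(Z_1+Z_2)+g(Z_2-Z_1),$$
where $|g|\le1/4$ and $g(d)=d/2$ for $|d|<1/2$. The two summands are independent, and the second is bounded and nonconstant. By Cramér's decomposition theorem, the limit is not normal.

## 5 Proofs

We write $|\cdot|$ for the Euclidean norm and $\lesssim$ for an inequality up to a constant independent of $n$ and $i$. Throughout, $n$ is large. After a reparametrization, $W^\top W=I$. Thus $h_i=|w_i|^2\le h$ and $\sum_ih_i=p$, and $\|\zeta\|_\infty\le\sqrt h|\zeta|$ for $\zeta\in\operatorname{col}(W)$.

A fit $\eta\in\operatorname{col}(W)$ and a vector $u\in\mathcal U$ are both optimal if and only if $u_i=\psi(y_i-\eta_i)$ whenever $y_i\ne\eta_i$. We also use
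$$\omega(s+s')\le2\omega(s)+2\omega(s'),\qquad |s||z|\le\omega(s)+z^2/2\quad(|z|\le1). \tag{6}$$

### 5.1 Proof of Lemma 1

Until the final step, assume $|y_i|\le3n$. Conditions (B1)–(B3) give a constant $0<\delta\le1/(2K)$ such that $f_i\gtrsim1$ on $[-\delta,\delta]$. In particular, $H$ and $H^{-1}$ are bounded. Integrating (B2) gives $P(|y_i|>r)\le(1+r)^{-1/K}$.

Let $\eta$ be the optimal fit of smallest Euclidean norm. Set
$$\xi_i=F_i(0)-1\{y_i\le0\},\qquad \nu_i=\tau-F_i(0),\qquad \eta^\circ=WH^{-1}W^\top\xi,$$
$$\Delta=\eta-\eta^\circ,\qquad \Omega=\sum_i\omega(\Delta_i),\qquad I=\{i:y_i=\eta_i\},\qquad J=\sum_{i\in I}|y_i|.$$
Since $y$ has a density, $|I|\le p$ almost surely. Also $E|\eta^\circ|^2\lesssim p$. Let $a_i$ be the value of $\eta_i$ when $y_i$ is replaced by zero, and put
$$e_i^0=1\{y_i\le a_i\}-1\{y_i\le0\},\qquad g_i(s)=F_i(s)-F_i(0).$$
If $E_i$ denotes integration over $y_i$ alone, then $E_ie_i^0=g_i(a_i)$.

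For fixed weights $|\kappa_i|\le2$, we shall also use
$$\eta^*=WH^{-1}W^\top\operatorname{diag}(\kappa_i\phi_i)\,\eta^\circ.$$
Both $\eta^\circ$ and $\eta^*$ have the form $WMW^\top\xi$ with $M$ deterministic and $\|M\|\lesssim1$. Let $\alpha=C_0\sqrt{h\log n}$, which tends to zero. For a large constant $C_0$, Hoeffding's inequality gives
$$P\{\max(\|\eta^\circ\|_\infty,\|\eta^*\|_\infty)>\alpha\}\le n^{-9}. \tag{7}$$
Comparison with the zero fit gives $|\eta_i|,|a_i|\lesssim n^2$, so all sums below are deterministically $O(n^5)$. Events of probability $O(n^{-9})$ therefore change their expectations by $O(p\alpha)$. We discard such events when applying pointwise bounds.

Two auxiliary lemmas take the place of a Taylor expansion.

**Lemma 2.** *Almost surely,*
$$|a_i|\le|\eta_i|,\qquad |e_i-e_i^0|\le1\{i\in I\},\qquad \eta_ie_i\ge a_ie_i^0.$$
*Moreover,*
$$E\sum_i|\eta_i-a_i|\lesssim p+EJ,\qquad E\sum_i\omega(\eta_i-a_i)\lesssim EJ.$$

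*Proof.* Fix all responses except $y_i$. We claim that $\eta_i$ is the projection of $y_i$ onto a closed interval $[a^-,a^+]$, possibly unbounded, that does not depend on $y_i$.

This is clear if $w_i=0$. Otherwise, add the penalty $|b|^2/l$ to the objective. The fitted value then minimizes $\rho(y_i-s)+C(s)$, where $C$ is strongly convex and does not depend on $y_i$. The claim holds for this problem, with $a^-$ and $a^+$ the minimizers of $C(s)+(1-\tau)s$ and $C(s)-\tau s$. As $l\to\infty$, the penalized fit converges to the optimal fit of smallest norm. Taking a subsequence along which the endpoints converge in $[-\infty,\infty]$ proves the claim.

Thus $a_i$ is the point of the interval nearest to zero, and $i\in I$ exactly when $y_i$ lies in the interval. If $i\notin I$, then $e_i=e_i^0$, and $e_i\ne0$ forces $\eta_i=a_i$. If $i\in I$, then $e_i^0=0$ almost surely, $|e_i|\le1$, and $\eta_ie_i=y_ie_i\ge0$. This proves the first three assertions.

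For any $\chi\ge0$, Fubini's theorem and (B2) give
$$E_i\Big|\int_{a_i}^{\eta_i}\chi(s)\,ds\Big|=\int_{a^-}^{a^+}\chi(s)\bar F_i(s)\,ds\lesssim E_i\big[\chi(y_i)(1+|y_i|)1\{i\in I\}\big].$$
Take $\chi=1$ for the first expectation bound. For the second, take $\chi(s)=\min(|s|,1)$ and note that $|s-a_i|\le|s|$ on the interval. ∎

**Lemma 3.** *For every $\epsilon>0$ there is $C_\epsilon$ such that $EJ\le\epsilon E\Omega+C_\epsilon p\alpha$ for all large $n$.*

*Proof.* We first construct a covering. Given $b\in\mathbb R^p$ and $d>0$, start at $b'=0$. While some $i$ has $|w_i^\top(b-b')|>d$, add $\pm(d/h)w_i$ to $b'$, with the sign of $w_i^\top(b-b')$. Each step lowers $|b-b'|^2$ by at least $d^2/h$. Hence $\|Wb-Wb'\|_\infty\le d$ after at most $h|b|^2/d^2$ steps. The vectors $Wb'$ reachable in $m$ steps belong to a deterministic set $\mathcal N(d,m)$ of size at most $(2n)^m$.

Fix $\gamma\in(0,1/8]$, and let $r$ range over the powers of two in $[\alpha/\gamma,3n]$. There are $O(\log n)$ such values. For deterministic $z$, define
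$$N_r(z)=\#\{i:r/2\le|z_i|\le3r,\ |y_i|>r,\ |y_i-z_i|\le2\gamma r\}.$$
Each eligible index is counted with probability at most
$$\min\{4K\gamma r,(1+r)^{-1/K}\}\le c(\gamma)\min(r,1),$$
where $c(\gamma)\to0$ as $\gamma\to0$. To see this, separate the cases $r\le\gamma^{-1/2}$ and $r>\gamma^{-1/2}$.

A sum $S$ of independent indicators satisfies $E\exp(S-2ES)\le1$. By a union bound, outside an event of probability $O(n^{-9})$,
$$N_r(z)\le2c(\gamma)\min(r,1)\,\#\{i:r/2\le|z_i|\le3r\}+12m\log n$$
for all $r$, all $m\ge1$ and all $z\in\mathcal N(\gamma r,m)$. The bound is trivial for $m=0$.

Let $I_r=\{i\in I:r<|y_i|\le2r\}$. By (7), $|y_i-\Delta_i|=|\eta_i^\circ|\le\gamma r$ on $I_r$. Approximate $\Delta$ within $\gamma r$ by some $z\in\mathcal N(\gamma r,m)$ with $m\le h|\Delta|^2/(\gamma r)^2$. Then $|I_r|\le\min\{p,N_r(z)\}$, so
$$|I_r|\le2c(\gamma)\min(r,1)\,\#\{i:r/4\le|\Delta_i|\le4r\}+\min\Big\{p,\frac{12h|\Delta|^2\log n}{\gamma^2r^2}\Big\}.$$
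Multiply by $2r$ and sum over $r$. In the first term, each $i$ appears at most five times and $r\min(r,1)\lesssim\omega(\Delta_i)$. For the second term, use $\sum_rr\min(p,D/r^2)\lesssim\sqrt{pD}$. The remaining indices of $I$ have $|y_i|\le2\alpha/\gamma$. Therefore, with a constant independent of $\gamma$,
$$J\lesssim p\alpha/\gamma+c(\gamma)\Omega+\gamma^{-1}\sqrt{hp\log n}\,|\Delta|.$$
Since $|\Delta|^2\le2\Omega\max(1,\sqrt h|\Delta|)$, we have
$$|\Delta|\le\sqrt{2\Omega}+2\sqrt h\,\Omega. \tag{8}$$
The second term of (8) contributes $o(1)\Omega$ to $J$, by (3). The first contributes at most an arbitrarily small multiple of $\Omega$, plus $O(hp\log n)=O(p\alpha)$. Choose $\gamma$ small and take expectations. ∎

We now prove Lemma 1 in five steps. Steps 1 and 2 show that $\eta$ is close to $\eta^\circ$. Steps 3 and 4 find the mean and the fluctuation of the weighted statistic. Step 5 removes the truncation.

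**Step 1. Linear statistics.** Put $R=\alpha(p+E\Omega+EJ)$. By Lemma 2 and (6),
$$E\sum_i\omega(a_i)\le E\sum_i\omega(\eta_i)\lesssim p+E\Omega. \tag{9}$$
Since $W^\top u=0$ and $W^\top\xi=W^\top\operatorname{diag}(\phi_i)\eta^\circ$,
$$\sum_i\zeta_ie_i=\sum_i\zeta_i\phi_i\eta_i^\circ+\sum_i\zeta_i\nu_i\qquad\text{for all }\zeta\in\operatorname{col}(W). \tag{10}$$

Let $\zeta=WMW^\top\xi$ be $\eta^\circ$ or $\eta^*$. Then $E\zeta=0$, and $\zeta_i-(w_i^\top Mw_i)\xi_i$ does not depend on $y_i$. Hence
$$\big|E\zeta_i\{e_i^0-g_i(a_i)\}\big|\lesssim h_iE\min(|a_i|,1)\lesssim\sqrt h\,\{h_i+E\omega(a_i)\}.$$
Replacing $e_i$ by $e_i^0$ in the expectation of (10) costs $O(p\alpha)$, by Lemma 2 and (7). Thus
$$E\sum_i\zeta_ig_i(a_i)=E\sum_i\zeta_i\phi_i\eta_i^\circ+O(R). \tag{11}$$
Also $|g_i(s)-\phi_is|\lesssim\omega(s)$ for all $s$. Lemma 2, (7) and (9) therefore give
$$E\sum_i|\zeta_i|\big\{|\eta_i-a_i|+|g_i(a_i)-\phi_ia_i|\big\}\lesssim R. \tag{12}$$

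**Step 2. The remainder $\Delta$.** Apply (6) with $z=\nu_i/\alpha$. Since $\sum_i\nu_i^2/\alpha^2\lesssim p^2/(nh)\le p$, we get $E\sum_i|\nu_i\eta_i|\lesssim R$. Lemma 2, identity (10) with $\zeta=\eta$, and (12) now yield
$$E\sum_ia_ig_i(a_i)\le E\sum_i\eta_ie_i=E\sum_i\phi_ia_i\eta_i^\circ+O(R).$$
Subtracting (11) with $\zeta=\eta^\circ$ gives
$$E\sum_i(a_i-\eta_i^\circ)\{g_i(a_i)-\phi_i\eta_i^\circ\}\lesssim R.$$
When $|\eta_i^\circ|\le\alpha$, the lower bound on $f_i$ near zero and (6) imply
$$(a_i-\eta_i^\circ)\{g_i(a_i)-g_i(\eta_i^\circ)\}\gtrsim\omega(a_i-\eta_i^\circ),$$
$$|a_i-\eta_i^\circ|\,|g_i(\eta_i^\circ)-\phi_i\eta_i^\circ|\lesssim\alpha\{\omega(a_i-\eta_i^\circ)+(\eta_i^\circ)^2\}.$$
Hence $E\sum_i\omega(a_i-\eta_i^\circ)\lesssim R$. By Lemma 2 and (6), $E\Omega\lesssim R+EJ$. As $\alpha\to0$, this gives $E\Omega\lesssim p\alpha+EJ$. Lemma 3 with a small $\epsilon$ then shows that
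$$E\Omega+EJ+E\sum_i\omega(a_i-\eta_i^\circ)+R\lesssim p\alpha. \tag{13}$$

We can now prove (5). By (9) and the Cauchy–Schwarz inequality,
$$E\sum_i|e_i|\lesssim p+E\sum_i\min(|a_i|,1)\lesssim\sqrt{np}.$$
Next, $\omega(y_i)|e_i|\le\omega(a_i)|e_i^0|+|y_i|1\{i\in I\}$. Separating the cases $|a_i|\le2|\eta_i^\circ|$ and $|a_i|>2|\eta_i^\circ|$ gives
$$E_i[\omega(a_i)|e_i^0|]\lesssim\omega(a_i)\min(|a_i|,1)\lesssim|\eta_i^\circ|^3+\omega(a_i-\eta_i^\circ).$$
Since $E\sum_i|\eta_i^\circ|^3\lesssim p\alpha$, the second bound in (5) follows from (13).

**Step 3. The mean.** We have $E_i[y_ie_i^0]=\int_0^{a_i}sf_i(s)\,ds$. For $|z|\le\alpha$ and every real $a$,
$$\int_0^asf_i(s)\,ds=\tfrac12\phi_iz^2+\phi_iz(a-z)+O\{|z|^3+\omega(a-z)\}.$$
For $|a|\le\delta$ this follows from (B1). For $|a|>\delta$, every term is $O(|a|)=O(\omega(a-z))$.

Take $a=a_i$ and $z=\eta_i^\circ$, and use Lemma 2, (12) and (13). This gives
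$$E\sum_i\kappa_iy_ie_i=\frac12\sum_i\kappa_i\phi_iE(\eta_i^\circ)^2+E\sum_i\kappa_i\phi_i\eta_i^\circ\Delta_i+O(p\alpha).$$
Because $\Delta\in\operatorname{col}(W)$, the second sum equals $\sum_i\eta_i^*\phi_i(\eta_i-\eta_i^\circ)$. Its mean is $O(p\alpha)$, by (11) and (12) with $\zeta=\eta^*$. Finally, (B3) gives $E(\eta_i^\circ)^2=s_i^2+O(h_ip/n)$. Thus, for all weights $|\kappa_i|\le2$,
$$E\sum_i\kappa_iy_ie_i=\mu+O(p\alpha),\qquad \mu=\frac12\sum_i\kappa_i\phi_is_i^2. \tag{14}$$

**Step 4. The fluctuation.** We use the convex distance inequality of Talagrand (1995, Theorem 4.1.1). For a vector $y$ with independent coordinates and a measurable set $A$, it states that
$$E\,e^{d(y,A)^2/4}\le\frac1{P(A)},\qquad d(y,A)=\sup_{|c|\le1}\inf_{y'\in A}\sum_i|c_i|1\{y_i\ne y_i'\}.$$
Using the fit $\eta(y)$ for the data $y'$ shows that $\Lambda(y)\le\Lambda(y')+2\sum_i|\eta_i(y)|1\{y_i\ne y_i'\}$. Hence, for every $s$,
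$$\Lambda(y)\le s+2|\eta(y)|\,d(y,\{\Lambda\le s\}).$$
By (8), (13) and (3), $E|\eta|\lesssim\sqrt p$.

Let $m$ be a median of $\Lambda$. For $s=m$, the distance exceeds $10\sqrt{\log n}$ with probability at most $2n^{-25}$. Thus $E(\Lambda-m)_+\lesssim\sqrt{p\log n}$. For $s=m-r$, the distance is at least $r/(8E|\eta|)$ on the event $\{\Lambda\ge m,\ |\eta|\le4E|\eta|\}$, which has probability at least $1/4$. Thus $P(\Lambda\le m-r)\le4e^{-cr^2/p}$ for some $c>0$. Together these give
$$E|\Lambda-E\Lambda|\lesssim\sqrt{p\log n}. \tag{15}$$

Now suppose $|y_i|\le2n$ and $|\kappa_i|\le1$. For $|\lambda|\le1/2$, the variables $y_i^\lambda=(1+\lambda\kappa_i)y_i$ satisfy all the preceding assumptions, with uniform constants. Their likelihood ratio statistic is
$$\Lambda(\lambda)=\min_{u\in\mathcal U}\sum_i(1+\lambda\kappa_i)y_i\{\psi(y_i)-u_i\}.$$
This function is concave, with supergradient $D(\lambda)=\sum_i\kappa_iy_i\{\psi(y_i)-u_i(y^\lambda)\}$.

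Apply (14) to $y^\lambda$ with weights $\kappa_i/(1+\lambda\kappa_i)$. Rescaling changes $\phi_i$ by $O(|\lambda|)$ and $s_i^2$ by $O(|\lambda|h_i)$. So $ED(\lambda)=\mu+O(p\alpha+p|\lambda|)$. For $\lambda>0$, concavity gives
$$D(\lambda)\le\frac{\Lambda(\lambda)-\Lambda(0)}\lambda\le D(0)\le\frac{\Lambda(0)-\Lambda(-\lambda)}\lambda\le D(-\lambda).$$
Both difference quotients therefore have mean $\mu+O(p\alpha+p\lambda)$. By (15),
$$E|D(0)-\mu|\lesssim p\alpha+p\lambda+\lambda^{-1}\sqrt{p\log n}.$$
The choice $\lambda=\frac12\min\{1,(\log n/p)^{1/4}\}$ proves (4).

**Step 5. Removing the truncation.** For general $y$, replace each $y_i$ with $|y_i|>n$ by $\operatorname{sign}(y_i)(n+U_i)$, where the $U_i$ are independent and uniform on $[0,1]$. The new variables satisfy (B1)–(B3) and are bounded by $2n$. By (9), (13) and $p=o(n)$, their fit has $\|\eta\|_\infty<n$ with probability tending to one.

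On this event the replacement changes no residual sign. The two data sets thus have the same dual solution, and $e_i=0$ at every altered coordinate. The left sides of (4) and (5) are unchanged. ∎

### 5.2 Proofs of Theorem 1 and Corollary 1

For deterministic $t\in\mathbb R^k$, put $y_i=\varepsilon_i-\tilde x_i^\top t$ and $S(t)=\sum_i\tilde x_iu_i(y)$. By duality, $-S(t)$ is a subgradient of $Q$ at $\theta+t$. The next lemma serves all three theorems.

**Lemma 4.** *Suppose that the $\tilde x_i$ and $f_i(0\mid x)$ are uniformly bounded and that (A3) holds. If, for every fixed $v$,*
$$n^{-1/2}S(B_n+v/\sqrt n)=Z-\Gamma v+o_p(1), \tag{16}$$
*then the conclusions of Theorem 1 hold.*

*Proof.* The function $q(v)=Q(\theta+B_n+v/\sqrt n)-Q(\theta+B_n)$ is convex. It lies between the left and right Riemann sums of its directional subgradient along $[0,v]$. Apply (16) on a finite partition, and then refine the partition, to obtain
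$$q(v)=\tfrac12v^\top\Gamma v-Z^\top v+o_p(1).$$
Pointwise convergence in probability of convex functions is uniform on compact sets [Pollard (1991)]. Apply this to $q(v)+Z^\top v$, along subsequences on which $\Gamma$ converges. The expansion is therefore uniform on compact sets.

Since $Z=O_p(1)$, with probability tending to one $q$ is smaller at $\Gamma^{-1}Z$ than on any fixed small sphere around that point. By convexity, every minimizer is $\Gamma^{-1}Z+o_p(1)$. The eigenvalues of $\Sigma$ are bounded away from zero, so Lindeberg's theorem gives (a).

Evaluating the expansion at the minimizer gives the first claim of (b). If $\sqrt nB_n$ is bounded, evaluating it also at $v=-\sqrt nB_n$ gives
$$2\{Q(\theta)-Q(\widehat\theta)\}=(Z+\sqrt n\,\Gamma B_n)^\top\Gamma^{-1}(Z+\sqrt n\,\Gamma B_n)+o_p(1).$$
When $f_i(0\mid x)\equiv\phi$, we have $\Gamma=\phi\Sigma/\{\tau(1-\tau)\}$, which completes (b). ∎

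*Proof of Theorem 1.* Let $t=B_n+v/\sqrt n$, so that $|t|\lesssim p/n+n^{-1/2}$. The density of $y_i$ is $f_i^t(s)=Ef_i(s+\tilde x_i^\top t\mid x_i)$. It satisfies (B1), with a larger constant.

For $s>0$ we have $F_i(s+\tilde x_i^\top t\mid x_i)\ge\tau/2$. At this argument, the minimum in (A1) is therefore at least $(\tau/2)(1-F_i)$. Averaging over $x_i$ proves (B2) for $s>0$, and the case $s<0$ is symmetric. By (A2), $P(y_i\le0)-\tau=O(|t|^2)=O(p/n)$, which is (B3). So Lemma 1 applies.

Write $S(t)=\sum_i\tilde x_i\psi(y_i)-\sum_i\tilde x_ie_i$. The sum $\sum_i\tilde x_i\{\psi(y_i)-\psi(\varepsilon_i)\}$ has mean $-n\Gamma t+O(n|t|^2)$ and variance $O(n|t|)$. Thus
$$\sum_i\tilde x_i\psi(y_i)=\sqrt nZ-n\Gamma t+o_p(\sqrt n). \tag{17}$$
Given $y$, the $e_i$ are fixed, and the $\tilde x_i$ are independent with means
$$m_i(y_i),\qquad m_i(s)=E[\tilde x_if_i(s+\tilde x_i^\top t\mid x_i)]/f_i^t(s).$$
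The conditional Chebyshev inequality gives
$$\sum_i\tilde x_ie_i=\sum_im_i(y_i)e_i+O_p\Big\{\Big(\sum_i|e_i|\Big)^{1/2}\Big\}. \tag{18}$$

Put $\kappa_i=E[f_i'(0\mid x_i)\tilde x_i]/\phi_i$. Near zero, (A1) and (A2) give $m_i(s)=\kappa_is+O(|t|+s^2)$. Since $m_i$ is bounded, $|m_i(s)-\kappa_is|\lesssim|t|+\omega(s)$ everywhere. By (5) and (18),
$$\sum_i\tilde x_ie_i=\sum_i\kappa_iy_ie_i+O_p\big(|t|\sqrt{np}+p\sqrt{h\log n}+(np)^{1/4}\big).$$
The error is $o_p(\sqrt n)$, by (3).

Apply (4) to each coordinate of $\kappa_i$, after scaling by a constant. Replacing $f_i^t(0)$ by $\phi_i$ in the centering term costs $O(p|t|)=o(\sqrt n)$. Hence, by (2),
$$\sum_i\tilde x_ie_i=\tfrac12\sum_i\kappa_i\phi_is_i^2+o_p(\sqrt n)=-n\Gamma B_n+o_p(\sqrt n).$$
Together with (17), this is (16). ∎

*Proof of Corollary 1.* Since $\operatorname{col}(W)$ contains the constants, (A2) holds with $\tilde x_i=v_i-E[f_i(0\mid x_i)v_i]/\phi_1$. All $\phi_i$ are equal, so $\sum_is_i^2=\tau(1-\tau)p/\phi_1^2$ and $B_n=pB/n$.

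In both designs, symmetry gives $h=p/n$. For the network, $p=N$ and $n=N(N-1)/2$, which proves (a). For the two-way panel, $p=N+T-1$. Apply Theorem 1(a) to the full panel and to its four halves. The linear terms in $3\widehat\theta-\bar\theta_1-\bar\theta_2$ add up to $\Gamma^{-1}Z/\sqrt n$, and the biases add up to $B/(NT)$. ∎

### 5.3 Proof of Theorem 2

Let $t=v/\sqrt n$. Equation (17) holds by continuity of $f$, and (18) holds as before. It suffices to show that $E\sum_i|e_i|=o(n)$ and $E\sum_i|m_i(y_i)||e_i|=o(\sqrt n)$.

**Step 1.** Replacing $y$ by $\varepsilon$ changes $\Lambda$ by $O(\sqrt n)$. Moreover,
$$\Lambda(\varepsilon)=\max_b\sum_i\int_0^{w_i^\top b}\psi(\varepsilon_i-s)\,ds.$$
The region $|s|>L$ contributes at most $\sum_i(|\varepsilon_i|-L)_+$. At a level $0<s\le L$, the integrand summed over $i$ is at most $\sum_i\psi(\varepsilon_i)1\{w_i^\top b>s\}$.

As $b$ varies, there are at most $\{en/(p+1)\}^{p+1}=e^{o(n)}$ such index sets, by Sauer's lemma for half-spaces. Hoeffding's inequality shows that the expected maximum of the sum is $o(n)$, uniformly in $s$. Negative levels are treated in the same way. Letting $n\to\infty$ and then $L\to\infty$ gives $E\Lambda=o(n)$.

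For every $d>0$, we have $\sum_i|e_i|\le\#\{i:|y_i|\le d\}+\Lambda/d$. Since $f$ is bounded, $E\sum_i|e_i|=o(n)$.

**Step 2.** Here (A2) means $E\tilde x_i=0$, so
$$|m_i(s)|f_i^t(s)\le K\int_{|r|\le K|t|}|f'(s+r)|\,dr.$$
Let $\pi_i(s)\in[0,1]$ be the expectation of $|e_i|$ with $y_i$ fixed at $s$. Translation is continuous in $L^1$, and $f_i^t\to f$ in $L^1$ uniformly in $i$. Thus, for every fixed $L$,
$$E|m_i(y_i)||e_i|\lesssim|t|\Big\{\int\pi_i|f'|+o(1)\Big\}\le|t|\Big\{L\,E|e_i|+\int|f'|1\{|f'|>Lf\}+o(1)\Big\}.$$
The last integral tends to zero as $L\to\infty$, because $f'=0$ almost everywhere on $\{f=0\}$. Summing over $i$ gives $o(\sqrt n)$. Hence (16) holds with $B_n=0$. ∎

### 5.4 Proof of Theorem 3

Let $t=B/T+v/\sqrt n$ and $y_{ij}=\varepsilon_{ij}-\tilde x_{ij}^\top t$. The dual problem separates by unit, so $S(t)=\sum_iS_i$ with independent summands. Fix a unit and drop its index from the observations. All bounds below are uniform over units.

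Write $T\tau=l+\vartheta$, with $l$ an integer and $0\le\vartheta<1$. If $r_j$ is the rank of $y_j$, the dual solution is
$$u_j=\tau-(1-\vartheta)1\{r_j\le l\}-\vartheta1\{r_j\le l+1\}.$$
Let $F^t$ and $q_t$ be the distribution and quantile functions of $y_j$. The variables $U_j=F^t(y_j)$ are independent and uniform.

**Step 1. The mean.** The event $r_j\le l$ says that $U_j$ is below the $l$th order statistic of the other $T-1$ variables. That order statistic has the $\operatorname{Beta}(l,T-l)$ law and is independent of $(\tilde x_j,U_j)$. Therefore
$$ES_i/T=\tau E\tilde x_j-E\Psi_t(V),\qquad \Psi_t(s)=E[\tilde x_j1\{U_j\le s\}],$$
where $V$ has law $(1-\vartheta)\operatorname{Beta}(l,T-l)+\vartheta\operatorname{Beta}(l+1,T-l-1)$. The beta moments give
$$EV=\tau,\qquad E(V-\tau)^2=\frac{\tau(1-\tau)}T+O(T^{-2}),\qquad |E(V-\tau)^3|+E(V-\tau)^4=O(T^{-2}).$$

We have $\Psi_t(s)=E[\tilde x_jF_i(q_t(s)+\tilde x_j^\top t\mid x_j)]$. By the implicit function theorem, this has bounded derivatives up to order four in $(s,t)$ on a fixed neighbourhood of $(\tau,0)$. It is also bounded for all $s$. Its cubic Taylor remainder in $s$ is thus $O((s-\tau)^4)$ on all of $[0,1]$.

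Condition (A2) gives $q_t(\tau)=O(|t|^2)$, and hence
$$\Psi_t(\tau)=\tau E\tilde x_j+E[f_i(0\mid x_j)\tilde x_j\tilde x_j^\top]t+O(|t|^2).$$
Differentiating twice in $s$ and using (A2) again gives
$$\Psi_t''(\tau)=E[f_i'(0\mid x_j)\tilde x_j]/\phi_i^2+O(|t|).$$
Summing over units, we obtain
$$ES(t)=-n\Gamma(t-B/T)+O\{n(T^{-2}+|t|^2)\}=-\sqrt n\,\Gamma v+O(N/T+1).$$
The error is $o(\sqrt n)$ because $N=o(T^3)$.

**Step 2. The variance.** Put $e_j'=\tau-1\{U_j\le\tau\}-u_j$. These numbers have a common sign, so
$$\sum_j|e_j'|=D,\qquad D=\big|T\tau-\#\{j:U_j\le\tau\}\big|,\qquad ED^4\lesssim T^2.$$
If $e_j'\ne0$, then $U_j$ lies between $\tau$ and the order statistic of rank $l$ or $l+1$. The function $m(s)=E(\tilde x_j\mid y_j=s)$ is bounded, and is $O(|s|+|t|)$ near zero. Thus $M=\max\{|m(y_j)|:e_j'\ne0\}$, with $\max\emptyset=0$, is bounded and tends to zero in probability. Conditioning on the $y_j$ yields
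$$E\Big|\sum_j\tilde x_je_j'\Big|^2\lesssim ED+(EM^4\,ED^4)^{1/2}=o(T).$$
Also, $\sum_j\tilde x_j\{\tau-1\{U_j\le\tau\}-\psi(\varepsilon_j)\}$ has variance $O(T|t|)=o(T)$. By independence across units,
$$S(t)-ES(t)=\sqrt nZ+o_p(\sqrt n).$$

**Step 3. Conclusion.** Steps 1 and 2 give (16), and Lemma 4 proves (a). For (b), apply (a) to the full panel and to both halves. They have the same $\Gamma$ and $B$. In $2\widehat\theta-\bar\theta$, the biases cancel and the linear terms add up to $\Gamma^{-1}Z/\sqrt n$. ∎
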